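# The regularity and the memory of deterministic pushdown objectives

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1978, Cohen and Gold asked whether one can decide if a deterministic pushdown automaton over infinite words recognises an ω-regular language. In terms of infinite duration games, this asks whether both players can play optimally for a pushdown objective using a finite chromatic memory. Decidability was known for weak automata. We settle the general case, together with its one-sided counterpart:

- if the language of a deterministic pushdown automaton is ω-regular, then it has a finite automaton of elementary size, so regularity, finite-memory determinacy and bi-positionality are decidable;
- the memory of a single player cannot be computed: no algorithm distinguishes positional pushdown objectives from those requiring infinite memory in a finite game.

## 1 Introduction

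### Context: Memory beyond ω-regular objectives

Two players, Eve and Adam, build an infinite path in an edge-coloured graph, and Eve wins if its sequence of colours lies in an objective $W\subseteq\Sigma^\omega$. How much must they remember in order to play optimally? One would like an algorithm that answers this question from a description of $W$.

**ω-regular objectives.** Casares and Ohlmann gave such algorithms for objectives described by finite parity automata [CO24, CO25]. Their characterisation of memory holds in the larger class $\mathrm{BC}(\mathbf\Sigma^0_2)$, and they suggest seeking decidability results for infinite-state models in this class [CO25, Section 5]. The structural theory of positionality has since moved higher in the Borel hierarchy [Sun26], but this does not by itself provide algorithms.

**Pushdown objectives.** The classical infinite-state model in $\mathrm{BC}(\mathbf\Sigma^0_2)$ is the deterministic pushdown automaton (DPDA). It expresses energy conditions and specifications of recursive programs. By a theorem of Bouyer, Randour and Vandenhove [BRV23], a finite chromatic memory suffices for both players in all games exactly when the objective is ω-regular. So the first question about the memory of pushdown objectives is an old question of automata theory.

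**The regularity problem.** Over finite words, Stearns showed in 1967 that regularity of the language of a DPDA is decidable [Ste67], and Valiant improved his bounds [Val75]. Cohen and Gold raised the problem for infinite words [CG78]. Löding and Repke solved it for weak automata, by a reduction to finite words [LR12]. As far as we know, it has remained open already for Büchi acceptance; see the survey [Löd14]. The companion problem of equivalence is undecidable, even for deterministic Büchi one-counter automata [BGHH17].

### Contributions

Our main result, Theorem 6, bounds the size of a finite automaton for any ω-regular language recognised by a DPDA. Silent moves and arbitrary parity or Muller conditions are allowed. We obtain the following picture.

1. **Regularity is decidable**, in elementary time, and an equivalent finite automaton can be computed when one exists.
2. **Finite-memory determinacy is decidable** for pushdown objectives, and so is bi-positionality. Both notions refer to arbitrary game graphs.
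3. **The memory of one player is uncomputable**, and positionality is undecidable, already for co-Büchi DPDAs.

**Our toolbox: Stack loops and minimal idempotents.** We assume that the language is recognised by a finite monoid of unknown size. We show that the idempotents at which acceptance changes are described exactly by loops of the DPDA, and can therefore be tracked by small automata. Organising loops by alternations of acceptance goes back to Wagner [Wag79]; see [CP97] for an algebraic version and [ES22] for a canonical one.

**Comparison with [Ste67, Val75, LR12].** These works bound the number of residuals by removing segments of the stack, and Section 3.2 adapts their pumping argument. Beyond weak automata this is not enough. Finitely many residuals no longer imply regularity, and having finitely many residuals is itself undecidable (Remark 19). The main new arguments are in Sections 3.4 and 3.5.

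## 2 Preliminaries

Alphabets are finite and $\varepsilon$ is the empty word. We write $\mathrm{Pref}(V)$ for the set of prefixes of words of $V$. The *residuals* of a language $X$ are the sets $u^{-1}X=\{w\mid uw\in X\}$, and $u$ *fixes* $X$ if $u^{-1}X=X$. An *elementary* bound is a tower of exponentials of fixed height.

### 2.1 Games, memory and monoids

A *game* consists of an objective $W$ and a directed graph of any size, without sinks, whose edges are coloured by $\Sigma$ and whose vertices are divided between Eve and Adam. A strategy is *optimal* if it wins from every vertex from which its owner can win. It has *finite memory* if its choices depend only on the current vertex and on the state of a finite automaton reading the edges played. The memory is *chromatic* if this automaton reads only colours.

An objective is *positional* if Eve always has an optimal strategy with one memory state, and *bi-positional* if both players do. It is *finite-memory determined* if one finite chromatic memory supports optimal strategies for both players in all games.

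**Theorem 1 ([BRV23]).** *An objective is finite-memory determined if and only if it is ω-regular.*

We use Ramsey's theorem and the following standard facts [PP04].

**Fact 2.**

1. *For every ω-regular $W$ there is a morphism $h$ from $\Sigma^*$ onto a finite monoid $M$, with $h^{-1}(1)=\{\varepsilon\}$, such that membership in $W$ of a product $u_0u_1\cdots$ of nonempty words depends only on $h(u_0),h(u_1),\dots$. The same then holds for every residual of $W$.*
2. *Two ω-regular languages with the same ultimately periodic words are equal.*
3. *In a finite monoid $M$, if $a\in Me$ and $MaM=MeM$, then $e\in Ma$.*

### 2.2 Pushdown automata

**Machines.** A *machine* has a finite set $Q$ of states, an initial state $q_0$ and a stack alphabet $\Gamma$. Its size is $|Q|+|\Sigma|+|\Gamma|$. A *configuration* is a word $sq\in\Gamma^*Q$, with the top of the stack on the right; its *height* is $|s|$. Thus a state is a configuration with empty stack. Each state $q$ is of one of three kinds:

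- *reading*: for each $a\in\Sigma$, the configuration $sq$ moves to $s\,\delta(q,a)$, reading $a$;
- *pushing*: $sq$ moves silently to $s\gamma q'$, where $\gamma$ and $q'$ depend only on $q$;
- *popping*: $s\gamma q$ moves silently to $s\,\delta(q,\gamma)$, and there is no move on the empty stack.

We write $c\xrightarrow{u}c'$ for a finite, possibly empty, run reading $u$, and $c\to^*c'$ if such a run exists for some $u$. If $c\xrightarrow{u}c'$ then $sc\xrightarrow{u}sc'$. Conversely, every run from $sc$ whose height stays at least $|s|$ arises in this way. *The run on $w$* from $c$ is the maximal run reading a prefix of $w$. Unless stated otherwise, *reachable* means reachable from $q_0$.

**Acceptance.** A *parity DPDA* is a machine with a priority on each state. It accepts $w\in\Sigma^\omega$ if the run on $w$ reads all of $w$ and the least priority seen infinitely often is even. The usual DPDAs with Muller acceptance translate into this format at exponential cost, by splitting transitions and adding a latest appearance record.

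It is convenient to read acceptance off the stack, as in [Ser04]. A *limit automaton* is a machine with a priority on each stack symbol, such that on every infinite input the run reads the whole input and its height tends to infinity. The stack then converges to an infinite word. The input is accepted if the least priority occurring infinitely often in that word is even.

**Lemma 3.** *Every parity DPDA can be effectively turned into an equivalent limit automaton of polynomial size.*

The proof is in Appendix A. Until the end of Section 3, we fix a limit automaton $\mathcal A$ with language $W$.

### 2.3 Summaries and loops

If a map on $\Gamma^*$ has finitely many values, and its value on $st$ is determined by its values on $s$ and $t$, we regard it as a morphism onto a finite monoid. Its *size* is its number of values.

**Summaries.** The *summary* $\mu(t)$ of $t\in\Gamma^*$ consists of its least priority ($\infty$ if $t$ is empty) and the two relations
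$$\{(q,r)\in Q^2\mid tq\to^* r\},\qquad \{(q,r)\in Q^2\mid tq\xrightarrow{\varepsilon} r\}.$$
A run that empties the stack $st$ first removes $t$, so $\mu$ is a morphism.

**Loops.** Let $\tau=(p,\eta)$, where $p$ is the state of a reachable configuration and $\eta\in\mu(\Gamma^+)$ is idempotent. A *$\tau$-loop* is a run
$$p\xrightarrow{g}tp\qquad\text{with }\mu(t)=\eta .$$
If there is one, we call $\tau$ a *type*. We write $V_\tau$ for the set of labels $g$ of $\tau$-loops, and $S_\tau$ for the set of their stack segments $t$. Both sets are closed under concatenation. Labels are nonempty, since a silent loop would stop $\mathcal A$ from reading its input. The set of *return states*
$$R_\tau=\{r\in Q\mid tp\to^*r\}$$
is the same for all $t$ with $\mu(t)=\eta$. The type is *accepting* if the priority in $\eta$ is even.

**Lemma 4.** *For every $w\in\Sigma^\omega$ and $n\in\mathbb N$, there are a type $\tau=(p,\eta)$ and a factorisation $w=x_0g_1g_2\cdots$ such that $|x_0|>n$, $q_0\xrightarrow{x_0}s_0p$ for some $s_0$, and all $g_i\in V_\tau$. A word of this form is in $W$ if and only if $\tau$ is accepting.*

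*Proof.* Consider the last visit of the run to each height. By Ramsey's theorem, infinitely many of these visits have a common state $p$, and a common summary $\eta$ for the segment between any two of them. This summary is idempotent, and starting at a late enough visit gives the factorisation. For the second claim, the limit stack is $s_0t_1t_2\cdots$ with $\mu(t_i)=\eta$ for all $i$. ∎

**Live configurations.** For $\tau=(p,\eta)$, a configuration $c$ is *$\tau$-live* if $c\to^*tp$ for some $t$ with $\mu(t)=\eta$. So $u\in\mathrm{Pref}(V_\tau)$ if and only if $u$ leads from $p$ to a $\tau$-live configuration. The next lemma lets us exchange loops of one type inside a loop of another.

**Lemma 5.** *Let $\tau=(p,\eta)$ and $\bar\tau=(\bar p,\bar\eta)$ be types, let $\mu(s)\eta=\mu(s)$, and let $t,t'\in S_\tau$. If $st'p$ is $\bar\tau$-live, then so is $stp$.*

*Proof.* As $stp\to^*stt'p$, it suffices to show that $stt'p$ is $\bar\tau$-live. Take a run witnessing that $st'p$ is.

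Suppose its height comes down to $|s|$, for the first time in the configuration $sr$. Then $sr$ is $\bar\tau$-live and $r\in R_\tau$. Since $\mu(tt')=\eta$, we have $stt'p\to^*sr$, as required.

Otherwise it comes from a run $t'p\to^*t''\bar p$ with $\mu(st'')=\bar\eta$. Then $stt'p\to^*stt''\bar p$, and $\mu(stt'')=\mu(st'')=\bar\eta$. ∎

## 3 Regularity of pushdown objectives

We first state the main theorem and its consequences.

**Theorem 6 (Main theorem).** *There is an elementary function $f$ with the following property. If a parity DPDA or a limit automaton of size $n$ recognises an ω-regular language, then this language is recognised by a nondeterministic Büchi automaton with at most $f(n)$ states.*

**Corollary 7 (Regularity).** *Whether a parity DPDA or a limit automaton recognises an ω-regular language is decidable in elementary time. If it does, an equivalent finite deterministic parity automaton can be computed.*

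*Proof.* By Lemma 3 we may start from a limit automaton. Both $W$ and its complement have nondeterministic pushdown automata of polynomial size. Indeed, simulate $\mathcal A$, and whenever the stored stack is empty allow a push to be declared final. A final symbol is output instead of stored. Require infinitely many outputs, with the appropriate parity.

Equality of $W$ with a given ω-regular language therefore reduces to two emptiness tests for Büchi pushdown automata, which are decidable. Try all Büchi automata with at most $f(n)$ states, and determinise a successful one. ∎

**Corollary 8 (Memory of both players).** *It is decidable whether the objective recognised by a parity DPDA is finite-memory determined, and whether it is bi-positional.*

*Proof.* The first claim follows from Theorem 1 and Corollary 7. Bi-positional objectives are finite-memory determined, and positionality is decidable for finite deterministic parity automata [CO24]. ∎

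For a finite-memory determined objective, the finite automaton can also be passed to the algorithms of [CO25]. These compute the exact memory and chromatic memory of each player, in the model of that paper, which allows uncoloured edges.

It is essential that Corollary 8 concerns both players, as Section 4 will show.

**Theorem 9 (Memory of one player).** *From a two-counter machine $\mathcal M$ one can compute a co-Büchi DPDA whose objective $W_{\mathcal M}$ satisfies:*

1. *if $\mathcal M$ does not halt, then $W_{\mathcal M}$ is prefix-independent and positional;*
2. *if $\mathcal M$ halts, then there is a finite game with objective $W_{\mathcal M}$ that Eve wins, but not with finite memory.*

### 3.1 Proof overview

For the rest of Section 3, assume that $W$ is ω-regular, and fix $h\colon\Sigma^*\to M$ as in Fact 2. A quantity is *small* if it is bounded by an elementary function of the size of $\mathcal A$ alone. We have no bound on $|M|$, and use only its finiteness.

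Two phenomena stand in the way. First, $\mathcal A$ may perform non-regular checks that have no effect on $W$. For instance, it may test successive blocks of the input against a language $K_1$ until one fails, then against $K_2$ until one fails, and so on, accepting if it switches finitely often. If $K_1\subseteq K_2$, then $K_1$ is irrelevant.

Second, segments deep in the stack may matter. Suppose that $\mathcal A$ pushes $n$ symbols on reading $a^n\#$, pops one per letter, and then checks that $b$ eventually occurs only at even distance from where the popping ended. This language is ω-regular, yet removing one symbol changes the residual, however high the stack is.

We proceed in three steps.

1. We show that a regular, recurrent residual of $\mathrm{Pref}(V_\tau)$ has a small automaton (Sections 3.2 and 3.3).
2. Among words $v$ that fix a residual $X$, we show that small automata determine whether $v^\omega\in X$ (Section 3.4). Minimal idempotents of $M$ select the loops of $\mathcal A$ that matter, which handles the first phenomenon.
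3. We show that the effect of a stack segment can be detected by a periodic word whose period pops such segments. By step 2, the period can be taken short. This handles the second phenomenon and bounds the number of residuals (Section 3.5).

### 3.2 Pumping the stack

We will pump in two settings, which we treat together. Fix a configuration $bp_0$, called the *base*, where $b\in\Gamma^*$ and $p_0$ is the state of some reachable configuration. In this subsection, reachability is from the base.

A *semantics* consists of a map $\lambda$ from reachable configurations to sets of finite or infinite words, and a morphism $\nu$ on $\Gamma^*$ refining $\mu$, such that:

- **(S0)** $\lambda$ takes a finite number $N$ of values;
- **(S1)** if $c\xrightarrow{u}c'$, then $\lambda(c')=u^{-1}\lambda(c)$;
- **(S2)** if $sc$ and $s'c$ are reachable, $\nu(s)=\nu(s')$, and the run on $w$ from $c$ never has an empty stack, then $w\in\lambda(sc)\iff w\in\lambda(s'c)$.

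The main example has base $q_0$ and sends $c$ to the set $L(c)$ of infinite words accepted from $c$. Its values are the residuals of $W$. It satisfies (S2) for every $\nu$, since acceptance ignores a finite prefix of the limit stack.

**Lemma 10.** *Every semantics has the following properties.*

1. *Let $\tau=(p,\eta)$ be a type, $sp$ reachable, $t\in S_\tau$ and $r\in R_\tau$. Then $\lambda(st^mr)=\lambda(sr)$ for every multiple $m$ of $N!$.*
2. *Let $sc$ and $s'c$ be reachable, with $\nu(s)=\nu(s')$. If $\lambda(sr)=\lambda(s'r)$ for all states $r$ with $c\to^*r$, then $\lambda(sc)=\lambda(s'c)$.*

*Proof.* (1) Let $p\xrightarrow{g}tp$. The sequence $\lambda(st^np)$ is obtained by iterating $X\mapsto g^{-1}X$ and has at most $N$ values. Hence $\lambda(st^Np)=\lambda(st^{N+m}p)$. Choose $u$ with $t^Np\xrightarrow{u}r$, and take the residual of both sides by $u$.

(2) Let $w$ be a word. If the run on $w$ from $c$ never has an empty stack, use (S2). Otherwise $w=uw'$ with $c\xrightarrow{u}r$, and we use (S1). ∎

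A *pumping triple* $(s,t,r)$ of type $\tau$ is as in Lemma 10(1), with the additional requirement $\nu(st)=\nu(s)$. A word *separates* two configurations if it belongs to exactly one of their values under $\lambda$. The semantics is *rigid* if $\lambda(str)=\lambda(sr)$ for every pumping triple.

**Lemma 11.** *Let $(s,t,r)$ be a pumping triple, and let $w$ separate $sr$ and $str$. Then $w$ is infinite, and there are states $r=r_0,r_1,\dots$ and a factorisation $w=u_1u_2\cdots$ with $tr_{j-1}\xrightarrow{u_j}r_j$ for all $j\ge1$.*

*Proof.* By Lemma 10(1), applied to $s$ and to $st$, the word $w$ separates $st^mr$ and $st^{m+1}r$ for arbitrarily large $m$. Define $u_j$ and $r_j$ successively, by running $\mathcal A$ from $tr_{j-1}$ on the unread part of $w$ until the stack is first empty.

Suppose that at stage $j$ the stack is never emptied. For $m\ge j$, reading $u_1\cdots u_{j-1}$ takes our two configurations to $st^{m-j}\,tr_{j-1}$ and $st^{m-j+1}\,tr_{j-1}$. By (S2), the rest of $w$ does not separate these, a contradiction.

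Suppose next that $u_i=\varepsilon$ for all $i>j$. For $m>j$ we have $t^{m-j}r_j\xrightarrow{\varepsilon}r_m$. Since $\mu(t)$ is idempotent, also $t^{m-j+1}r_j\xrightarrow{\varepsilon}r_m$. So $u_1\cdots u_j$ takes both configurations to $sr_m$, again a contradiction.

Hence all stages are defined and infinitely many $u_j$ are nonempty. ∎

**Lemma 12.** *For a rigid semantics, the number of values $\lambda(bc)$ with $p_0\to^*c$ is bounded by an elementary function of the sizes of $\mathcal A$ and $\nu$. The bound depends neither on $b$ nor on $N$.*

*Proof.* For a given value, choose $c=sq$ of minimal height. It suffices to bound $|s|$. In a run $p_0\to^*sq$, consider the last visit to each height up to $|s|$. If $|s|$ exceeds an elementary bound, the finite Ramsey theorem gives four of these visits with the same state $p$, and the same $\nu$-value for the segment between any two. Thus $s=s_0t_1t_2t_3s_1$, where the $t_i$ are nonempty and have the same idempotent $\nu$-value, and
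$$p_0\to^*s_0p,\qquad p\to^*t_ip\quad(i=1,2,3),\qquad p\to^*s_1q .$$

Put $\tau=(p,\mu(t_1))$ and $s'=bs_0t_1$. For every $r\in R_\tau$, the triple $(s',t_2,r)$ is a pumping triple, so $\lambda(s't_2r)=\lambda(s'r)$. Every $r$ with $t_3s_1q\to^*r$ lies in $R_\tau$, because $t_3p\to^*t_3s_1q$. Lemma 10(2) now gives $\lambda(bsq)=\lambda(bs_0t_1t_3s_1q)$. Since $p_0\to^*s_0t_1t_3s_1q$, this contradicts minimality. ∎

### 3.3 Small automata for prefixes of loops

A prefix-closed language $F\subseteq\Sigma^*$ is *recurrent* if every $u\in F$ has an extension $uu'$ that fixes $F$.

**Lemma 13.** *There is a small number $B$ with the following property. Let $\tau$ be a type, $y\in\mathrm{Pref}(V_\tau)$ and $F=y^{-1}\mathrm{Pref}(V_\tau)$. If $F$ is regular and recurrent, then it has at most $B$ residuals.*

*Proof.* Write $\tau=(p,\eta)$. For any configuration $c$ and stack $s$, put
$$P(c)=\{u\mid c\xrightarrow{u}c'\text{ for some $\tau$-live }c'\},\qquad \nu(s)=\{(\mu(s'),\mu(s''))\mid s=s's''\}.$$
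Then $P(p)=\mathrm{Pref}(V_\tau)$, and $\nu$ is a morphism of small size refining $\mu$.

We check (S1). Let $c\xrightarrow{u}c'$. Clearly $P(c')\subseteq u^{-1}P(c)$. If $uv\in P(c)$, extend a witnessing run to some $tp$ with $\mu(t)=\eta$, and then by one more $\tau$-loop. All configurations on the resulting run are live. It reads a proper extension of $uv$, so by determinism it passes through $c'$ after reading $u$. Hence $v\in P(c')$.

For (S2), cut a run witnessing liveness at a point of minimal height. This shows that $sq$ is live if and only if there are a factorisation $s=s's''$, a state $r$ and a stack $t$ with $s''q\to^*r\to^*tp$ and $\mu(s't)=\eta$. So liveness of $sq$ depends only on $\nu(s)$ and $q$, and (S2) follows.

Extend $y$ to the label of a $\tau$-loop $p\xrightarrow{g}tp$. The sets $P(t^np)$, for $n\geq1$, are nonempty residuals of $F$. They are finitely many, so after replacing the loop by a power we may assume $P(ttp)=P(tp)$. With base $tp$, the pair $(P,\nu)$ satisfies (S0), and is thus a semantics. Its values contain only finite words, so it is rigid by Lemma 11.

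By recurrence, every nonempty residual of $F$ has the form $u^{-1}P(tp)$ with $u\in P(tp)$. Choose $c$ with $tp\xrightarrow{u}c$. Then $p\xrightarrow{gu}c$, and
$$u^{-1}P(tp)=u^{-1}P(ttp)=P(tc).$$
Lemma 12, with $b=t$ and $p_0=p$, bounds the number of these sets. ∎

### 3.4 Acceptance of periodic words

Write $v\equiv v'$ if $v$ and $v'$ induce the same transformation of the states in every complete deterministic automaton over $\Sigma$ with at most $B$ states. This is a congruence of small index. The following is the core of the proof.

**Proposition 14.** *Let $X$ be a residual of $W$, and let $v\equiv v'$ be nonempty words that both fix $X$. Then $v^\omega\in X$ if and only if $v'^\omega\in X$.*

Fix $X$. Let $I$ be the set of idempotents $e\ne1$ of $M$ such that the words of $h^{-1}(e)$ fix $X$. For $e\in I$, the set $(h^{-1}(e))^\omega$ is either contained in $X$ or disjoint from it. We call $e$ *accepting* or *rejecting* accordingly, and refer to this as its *sign*. We order $I$ by $e'\le e$ if $ee'=e'e=e'$. Put
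$$F_e=\{u\in\Sigma^*\mid e\in e\,h(u)\,M\}.$$
This language contains $\varepsilon$ and is prefix-closed and recurrent. Membership in it depends only on $h(u)$, so it is regular.

A *window* for $e\in I$ is a triple $(\tau,x,y)$, where $\tau=(p,\eta)$ is a type, $q_0\xrightarrow{x}sp$ for some $s$, and
$$(xy)^{-1}W=X,\qquad y^{-1}\mathrm{Pref}(V_\tau)=F_e .$$
By Lemma 13, if $e$ has a window then $F_e$ has at most $B$ residuals. A *frame* is either $\Sigma^*$ or a language $F_f$, where $f\in I$ has a window.

**Lemma 15.** *Let $F$ be a frame. Let $e$ be minimal among the elements of $I$ that have a given sign and whose preimage under $h$ is contained in $F$. Then $e$ has a window.*

*Proof.* Let $E=h^{-1}(e)$ and fix $z\in E$. If the frame is given as $F_f$, take a window $(\bar\tau,\bar x,\bar y)$ for $f$ and put $y_0=\bar x\bar y$. Otherwise let $y_0$ be any word with $y_0^{-1}W=X$. In both cases, all words of $y_0E^*$ have residual $X$.

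**Step 1: Choosing the type.** An *anchor* consists of a type $\tau=(p,\eta)$ with the same sign as $e$, a run $q_0\xrightarrow{x_0}s_0p$ with $|x_0|>|y_0|$, and two $\tau$-loops $p\xrightarrow{g_1}t_1p$ and $p\xrightarrow{g_2}t_2p$. We write $x=x_0g_1$. We claim that for some anchor there is a word $y$ beginning with $g_2$ such that
$$xy\in y_0E^*\qquad\text{and}\qquad yE^*\subseteq\mathrm{Pref}(V_\tau). \tag{1}$$

Suppose not. We build a word of $y_0E^\omega$ by a Baire category argument, treating the countably many anchors in turn and appending only words of $E$. For the current anchor, first make the word longer than $xg_2$. If it begins with $xg_2$, the failure of (1) lets us extend it to a word outside $x\,\mathrm{Pref}(V_\tau)$. In either case, no infinite extension lies in $xg_2V_\tau^\omega$.

The limit word is in $W$ exactly when $e$ is accepting. So Lemma 4 places it in $xg_2V_\tau^\omega$ for some anchor, a contradiction.

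Fix an anchor and $y$ satisfying (1). We show that $(\tau,x,yzz)$ is a window for $e$. The residual of $xyzz$ is $X$. If $u\in F_e$, then $zuu'\in E$ for some $u'$, so $yzzu\in\mathrm{Pref}(V_\tau)$ by (1).

For the converse, suppose that $g=yzzuu'$ labels a $\tau$-loop $p\xrightarrow{g}tp$. We must show that $u\in F_e$.

**Step 2: An idempotent below $e$.** Put $k=zuu'yz$, so that $yzk^m=g^myz$ for all $m$. Let $N$ be the number of residuals of $W$. Choose a positive multiple $m$ of $N!$ such that $e'=h(k^m)$ is idempotent. Since $k$ begins and ends with $z$, we have $ee'=e'e=e'$.

Apply Lemma 10 to the semantics $(L,\mu)$, with $s=s_0t_1$. The first part gives $L(st^mr)=L(sr)$ for all $r\in R_\tau$. As $\mu(st^m)=\mu(s)$, the second part gives $L(st^mt_2p)=L(st_2p)$. In other words, $xg^mg_2$ and $xg_2$ have the same residual. Since $y$ begins with $g_2$, so do $xg^myz=xyzk^m$ and $xyz$. Thus $k^m$ fixes $X$, and $e'\in I$.

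Moreover, $xyzk^\omega=xg^\omega$, which by Lemma 4 is in $W$ exactly when $\tau$ is accepting. So $e'$ has the same sign as $e$.

**Step 3: Staying in the frame.** We show that $h^{-1}(e')\subseteq F$. Only the case $F=F_f$ needs a proof. Write $\bar\tau=(\bar p,\bar\eta)$ and $q_0\xrightarrow{\bar x}\bar s\bar p$. Since $|x_0|>|y_0|$, we have $x_0=\bar xx'$ with $x'$ nonempty. Also
$$xy\in y_0E^*\subseteq y_0F_f\subseteq\bar x\,\mathrm{Pref}(V_{\bar\tau}).$$
So $x'g_1g_2$ is a prefix of the label of a $\bar\tau$-loop, and by appending another loop we may take it to be a proper prefix. By determinism, the configurations $s_0p$ and $s_0t_1t_2p$ occur along this loop, executed above $\bar s$. Therefore $s_0=\bar ss'$, where $\bar p\xrightarrow{x'}s'p$ and $s't_1t_2p$ is $\bar\tau$-live.

By Lemma 5, applied to the stack $s't_1$, the configuration $s't_1t^{m+1}p$ is $\bar\tau$-live too. Hence $xg^{m+1}\in\bar x\,\mathrm{Pref}(V_{\bar\tau})$. This word has the prefix $xyzk^m=y_0z'k^m$, for some $z'\in E$. By the definition of a window, $z'k^m\in F_f$. Since $h(z'k^m)=ee'=e'$, we obtain $h^{-1}(e')\subseteq F_f$.

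**Conclusion.** By minimality, $e'=e$. As $k^m$ begins with $zu$, we get $e\in e\,h(u)\,M$, that is, $u\in F_e$. ∎

*Proof of Proposition 14.* Suppose that exactly one of $v^\omega,v'^\omega$ is in $X$. Raising both words to a common power, we may assume that $h(v)$ and $h(v')$ are elements of $I$, with opposite signs.

Call $f\in I$ *good* if it has a window and $v,v'\in F_f$. We first observe that if $e$ has a window and $e\le h(v)$, then $e$ is good. Indeed, $e\,h(v)=e$, so $v\in F_e$. The minimal automaton of $F_e$ has at most $B$ states and $v\equiv v'$, so $v'\in F_e$ as well. The same holds if $e\le h(v')$.

Take a minimal element of $I$ below $h(v)$ with the sign of $h(v)$. It has a window by Lemma 15, with frame $\Sigma^*$, so good elements exist. Choose a good $f$ for which $MfM$ is maximal under inclusion. By symmetry, assume that $h(v)$ and $f$ have opposite signs.

Let $e$ be minimal among the elements of $I$ below $h(v)$ that have the sign of $h(v)$ and whose preimage is contained in $F_f$. There is such an element, as $h(v)$ itself qualifies. By Lemma 15, with frame $F_f$, it has a window, so it is good.

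Since $h^{-1}(e)\subseteq F_f$, we have $f=fem$ for some $m\in M$. Hence $MfM\subseteq MfeM\subseteq MeM$, and these ideals are equal by maximality. Fact 2(3) gives $e=nfe$ for some $n\in M$. Choose words $\alpha,\beta$ with $h(\alpha)=fe$ and $h(\beta)=emf$. Then
$$h(\alpha\beta)=(fem)f=f,\qquad h(\beta\alpha)=emfe=n(fem)fe=nfe=e .$$
The word $\alpha$ fixes $X$, and $(\alpha\beta)^\omega=\alpha(\beta\alpha)^\omega$. So $e$ and $f$ have the same sign, a contradiction. ∎

### 3.5 Bounding the number of residuals

**Proposition 16.** *The number of residuals of $W$ is small.*

*Proof.* By Lemma 12, it suffices to find $\nu$ of small size such that $(L,\nu)$ is rigid.

**Short periods.** For a type $\tau=(p,\eta)$ and a state $r$, let
$$D(\tau,r)=\{v\in\Sigma^+\mid tr\xrightarrow{v}r\text{ for some }t\in S_\tau\}.$$
The set $S_\tau$ has a small nondeterministic finite automaton. Indeed, for $n\ge1$, cutting at the last visit to each height shows that $p\to^*\gamma_1\cdots\gamma_np$ if and only if there are states $p=p_0,\dots,p_n=p$ with $p_{i-1}\to^*\gamma_ip_i$ for all $i$. The condition $\mu(t)=\eta$ is checked in parallel.

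So $D(\tau,r)$ is accepted by a small nondeterministic pushdown automaton, which first pushes $t$ and then simulates $\mathcal A$. The same holds for its intersection with a class of $\equiv$. A pushdown automaton with nonempty language accepts a word of length at most exponential in a polynomial of its size. Hence there is a small $\ell$ such that every word of any $D(\tau,r)$ is $\equiv$-equivalent to a word of $D(\tau,r)$ of length at most $\ell$.

**The morphism.** Let $U=\{v^\omega\mid 1\le|v|\le\ell\}$. This set is small and closed under taking suffixes. Let $\nu(t)$ record $\mu(t)$ and, for every $q\in Q$ and $w\in U$, the outcome of the run on $w$ from $tq$:

- if the run reaches the empty stack, the state and the unread suffix at the first such moment;
- otherwise, whether the run is accepting.

This is a morphism of small size. If $sr$ and $s'r$ are reachable and $\nu(s)=\nu(s')$, then no word of $U$ separates them.

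**Rigidity.** Let $(s,t,r)$ be a pumping triple of type $\tau=(p,\eta)$, and suppose that $w$ separates $sr$ and $str$. Take the factorisation of Lemma 11. Each of its states $r_j$ lies in $R_\tau$, since $t^{j+1}p\to^*t^jr\to^*r_j$.

By Ramsey's theorem, we can group the factors as $w=uv_1v_2\cdots$, so that all cuts are at the same state $r'$, and the $v_i$ are nonempty and have the same image under $h$. Put $v=v_1$. By Fact 2(1), the word $uv^\omega$ also separates $sr$ and $str$. Furthermore, $v\in D(\tau,r')$, and $t^jr\xrightarrow{u}r'$ for some $j$.

Let $m>j$ be a multiple of $N!$. By Lemma 10(1), $uv^\omega$ separates $st^mr$ and $st^{m+1}r$. Therefore
$$v^\omega\text{ separates }s_1r'\text{ and }s_2r',\qquad\text{where }s_1=st^{m-j},\quad s_2=st^{m-j+1}.$$

Let $X_i=L(s_ir')$ for $i=1,2$. We claim that $d^m$ fixes $X_i$ for every $d\in D(\tau,r')$. Indeed, choose $t'\in S_\tau$ with $t'r'\xrightarrow{d}r'$. Lemma 10(1) gives $X_i=L(s_it'^mr')$, and $d^m$ leads from this configuration to $s_ir'$.

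Now choose $v'\in D(\tau,r')$ with $v'\equiv v$ and $|v'|\le\ell$. Both $v^m$ and $v'^m$ fix $X_i$, so Proposition 14 gives
$$v^\omega\in X_i\iff v'^\omega\in X_i\qquad(i=1,2).$$
Thus $v'^\omega\in U$ separates $s_1r'$ and $s_2r'$. This is impossible, since $\nu(s_1)=\nu(s)=\nu(s_2)$. ∎

### 3.6 From residuals and periods to an automaton

*Proof of Theorem 6.* By Lemma 3 it suffices to treat the limit automaton $\mathcal A$. Write $v\approx v'$ if $v\equiv v'$ and $v^{-1}X=v'^{-1}X$ for every residual $X$ of $W$. By Proposition 16, this congruence has small index.

Let $x\approx x'$ and $v\approx v'$, with $v,v'$ nonempty. Choose $m\geq 1$ such that $v^m$ acts idempotently on residuals. Then $xv^m$ and $x'v'^m$ have the same residual, and both $v^m$ and $v'^m$ fix it. By Proposition 14,
$$xv^\omega\in W\iff x'v'^\omega\in W. \tag{2}$$

Write $[v]$ for the set of nonempty words $\approx$-equivalent to $v$. Let $W'$ be the union of the languages $[x][v]^\omega$, over all nonempty $x,v$ with $vv\approx v$ and $xv^\omega\in W$. This language has a small Büchi automaton, and it contains every ultimately periodic word of $W$.

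Conversely, take an ultimately periodic word in one of these languages $[x][v]^\omega$. Infinitely many cuts of its factorisation are followed by the same suffix, so it can be written $x'v'^\omega$ with $x'\approx xv$ and $v'\approx v$. It lies in $W$ by (2). Fact 2(2) now gives $W=W'$. ∎

## 4 The memory of a single player

In this section we prove Theorem 9. We first build a positional objective, and then hide the halting problem inside it.

Let $\Delta$ be the set of transitions of the two-counter machine $\mathcal M$, and $\bar\Delta$ a disjoint copy. The alphabet is $\{a,b,?,\#\}\cup\Delta\cup\bar\Delta$. A *block* is a word whose only $\#$ is its last letter. For a set $K$ of blocks, let $\mathrm{Ev}(K)$ be the set of infinite words that, when cut after each $\#$, have only finitely many blocks outside $K$. This objective is prefix-independent and contains all words with finitely many $\#$.

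**A positional objective.** Consider the following partial deterministic automaton on the well-order $0<1<\dots<\top$. For $n\in\mathbb N$,
$$n\cdot a=n+1,\qquad n\cdot b=\max(n-1,0),\qquad 0\cdot{?}=0,\qquad (n+1)\cdot{?}=\top .$$
The letters $a,b,?$ leave $\top$ unchanged, and letters of $\Delta\cup\bar\Delta$ leave every state unchanged. The letter $\#$ leads from $\top$ to $0$ and cannot be read from other states.

The automaton is monotone: if $c\le c'$ and $c\cdot\sigma$ is defined, then $c'\cdot\sigma$ is defined and $c\cdot\sigma\le c'\cdot\sigma$. Let $K_0$ be the set of blocks readable from $0$, and $W_0=\mathrm{Ev}(K_0)$. A word is in $W_0$ exactly when one of its suffixes is readable from some state.

The next proof is the usual argument for monotone automata [Kop06, Ohl23, OS24].

**Lemma 17.** *The objective $W_0$ is positional.*

*Proof.* In a game, take the disjoint union of the trees of winning strategies, one from each winning vertex. All infinite paths of this forest are labelled in $W_0$.

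Every nonempty induced subgraph has a node from which all finite paths in the subgraph are readable from $\top$. Otherwise, concatenating unreadable paths would give an infinite path with no readable suffix. Remove all such nodes, and repeat transfinitely. Give a node removed at stage $\alpha$ the label $(\alpha,c)$, where $c$ is the least state from which all its paths in the current subgraph are readable. Every edge of colour $\sigma$, from a label $(\alpha,c)$ to a label $(\alpha',c')$, then satisfies
$$\alpha>\alpha',\qquad\text{or}\qquad\alpha=\alpha'\text{ and }c\cdot\sigma\ge c'. \tag{3}$$

For each winning vertex, choose a node above it with lexicographically least label, and let Eve copy the move made at that node. Decreasing the target label preserves (3), so the chosen labels satisfy (3) along every resulting play. The first component eventually stabilises. From then on the play is readable, by monotonicity. ∎

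**Encoding computations.** We run the machine forwards and then backwards, a device of Schmitz and Zetzsche [SZ19]. Encode counter values $(i,j)$ by $2^i3^j$, so that the initial code is $1$. A transition $\sigma\in\Delta$ multiplies the code by a positive rational $k_\sigma$, and its guard depends only on the code modulo $6$. Put $k_{\bar\sigma}=1/k_\sigma$. Let $K_1$ consist of the blocks
$$a\;\prod_{i=1}^{2n}\big(b^{m_i}\;?\;\sigma_i\;a^{k_{\sigma_i}m_i}\big)\;b\;?\;\#$$
in which all exponents are positive integers and:

- $\sigma_1\cdots\sigma_n$ is a path from the initial to the halting control state;
- for $i\le n$, the number $m_i$ satisfies the guard of $\sigma_i$, and $\sigma_{2n+1-i}=\bar\sigma_i$.

A DPDA recognises $K_1$: it checks each ratio on top of its stack, and stores $\sigma_1,\dots,\sigma_n$ underneath.

**Lemma 18.** *The machine $\mathcal M$ halts if and only if $K_1\not\subseteq K_0$.*

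*Proof.* A block as above is outside $K_0$ exactly when every $?$ is read in state $0$. This means
$$1\le m_1,\qquad k_{\sigma_i}m_i\le m_{i+1}\quad(i<2n),\qquad k_{\sigma_{2n}}m_{2n}\le1 .$$
The product of all the $k_{\sigma_i}$ is $1$, so these inequalities must all be equalities. The first half of the block then describes a halting computation. Conversely, a halting computation followed by its reversal gives such a block. ∎

*Proof of Theorem 9.* Let $W_1=\mathrm{Ev}(K_1)$ and
$$W_{\mathcal M}=W_0\;\cup\;\{a^n\#^nb\mid n\ge1\}\,W_1 .$$
The objective $W_0$ has a co-Büchi DPDA. So does $W_0\cup W_1$: test blocks against $K_0$ until one fails, then against $K_1$ until one fails, and so on, and accept if there are finitely many switches.

To recognise $W_{\mathcal M}$, first check whether the input begins with some $a^n\#^nb$. If it does, continue with the automaton for $W_0\cup W_1$, and otherwise with that for $W_0$. The check terminates on every input except $a^\omega$, which we accept.

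If $\mathcal M$ does not halt, then $W_1\subseteq W_0$. So $W_{\mathcal M}=W_0$, which is positional by Lemma 17.

If $\mathcal M$ halts, take $v\in K_1\setminus K_0$, so that $v^\omega\in W_1\setminus W_0$. Consider the following finite game. Adam starts at a vertex with an $a$-loop and an $a$-edge to a vertex of Eve. Her vertex has a $\#$-loop and a $b$-edge to a cycle labelled $v$. Eve wins the play $a^\omega$, loses $a^n\#^\omega$, and wins $a^n\#^mbv^\omega$ exactly when $m=n$.

She therefore wins by counting. With finite memory, two different values of $n$ reach her vertex in the same memory state and receive the same answer, so she loses one of these plays. ∎

**Remark 19.** The objective $W_{\mathcal M}$ has one residual if $\mathcal M$ does not halt, and infinitely many otherwise. So it is undecidable whether a pushdown objective has finitely many residuals.

## 5 Conclusions and open questions

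We proved that regularity is decidable for deterministic pushdown automata over infinite words. For pushdown objectives, one can thus decide whether both players have finite chromatic memory, although the same question for one player is undecidable.

**Size of the finite automaton.** Our bound is a tower of fixed height, which we have not tried to optimise. Over finite words, the blow-up to deterministic finite automata is doubly exponential [MF71, Val75].

**Question 1.** What is the optimal blow-up from parity DPDAs with ω-regular language to finite deterministic parity automata?

**Closed objectives.** Theorem 9 hides a computation in a check that does not affect the language, and uses co-Büchi acceptance to do so.

**Question 2.** Is the memory of Eve computable for topologically closed pushdown objectives?

## A Proof of Lemma 3

**Reading the whole input.** Add a reading sink of odd priority. Begin the run by pushing a fresh bottom symbol, and go to the sink if it is ever popped. Call a state *divergent* if, started with empty stack, it makes infinitely many moves without reading. This is decidable, by pushdown emptiness. Replace every divergent state by the sink. These changes affect only runs that were already rejecting.

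A *step* of an infinite run is a time after which the height never drops below its current value. Every infinite run has infinitely many steps. An infinite silent run of the new machine would have a divergent state at one of its steps, which is impossible. So the new machine reads every input entirely.

**Moving priorities to the stack.** Add a stack symbol, called a *token*, for each priority. Give the original stack symbols a priority larger than those of all tokens. To simulate a move from $q$, first push the token for the priority of $q$. If $q$ is reading or pushing, then make its move. If $q$ is popping, remove tokens until an original symbol $\gamma$ has been popped, push one token with the least priority just removed, and go to $\delta(q,\gamma)$.

The stack present at a step of the original run is never popped afterwards. Between two consecutive steps, the original run reads one letter, or makes a push that is never undone, or makes a push and continues up to the matching pop. In each case the new stack grows by a nonempty word, whose least priority is the least priority of the states from which these moves were made.

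Hence the height tends to infinity, and the least priority occurring infinitely often is the same in the limit stack as in the original run. ∎
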